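\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{times}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Rot}{\mathfrak R}
\newcommand{\Lop}{\mathcal L}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\LO}{\omega^\nu_{\mathrm{LO}}}
\title{The inviscid limit of 2D Navier--Stokes up to and across\\ a three-vortex collision}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider the two-dimensional Navier--Stokes flow issued from three point
vortices which, without viscosity, collide at $t=1$. We show that its $L^1$
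distance to the corresponding sum of Lamb--Oseen vortices is comparable to
$\nu t/(1-t+\nu)$ on the whole interval $0<t\le1$. This approximation is
therefore valid exactly when $1-t\gg\nu$. We then identify what replaces it.
There is a smooth Euler solution, defined for all real times and independent
of $\nu$, a rescaling of which approximates the viscous vorticity with $L^1$
error $O(\nu)$ on $0<t\le1+T\nu$, for every fixed $T$. We also treat
collisions of any number of vortices that take place at the self-similar rate.
\end{abstract}
\tableofcontents

\section{Introduction}
In an ideal planar fluid, $N$ point vortices with nonzero circulations
$\Gamma_k$ obey the Helmholtz--Kirchhoff system
\begin{equation}\label{eq:PV}
 \dot z_k=\sum_{j\ne k}\Gamma_jK(z_k-z_j),\qquad z_k(0)=z_k^0,\qquad
 K(x)=\frac{x^\perp}{2\pi|x|^2}.
\end{equation}
For each viscosity $\nu>0$, the same data generate a unique global solution
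$\omega^\nu$ of the Navier--Stokes equations \cite{GG05}. On a fixed time
interval without collisions, Gallay \cite{Ga11} showed that $\omega^\nu(t)$
lies within $O(\nu t)$ in $L^1$ of
\[
 \LO(t,x)=\sum_{k=1}^N\frac{\Gamma_k}{\nu t}\,
 G\!\left(\frac{x-z_k(t)}{\sqrt{\nu t}}\right),\qquad
 G(\xi)=\frac1{4\pi}e^{-|\xi|^2/4}.
\]
Another proof is given in \cite{Ng3}. Much longer times have been reached for
rigid configurations \cite{DG,ZZ,DD}.

Three vortices can collide, say at $t=1$, by shrinking along similar spirals
\cite{Ar10}. For such data, Nguyen \cite{Ng1} proved that, for each fixed
$0<\gamma<1$ and for $\nu\le\nu_\gamma$,
\begin{equation}\label{eq:Nguyen}
 \sup_{0<t\le1-\nu^\gamma}\|\omega^\nu(t)-\LO(t)\|_{L^1}
 \le C_\gamma\nu^{1-\gamma}.
\end{equation}
Dolce and Tirotta \cite{DT} independently obtained a result of this type for
small $\gamma$. Both results stop while the vortex cores are still small
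compared with their separation. The cores meet when $1-t$ is of order $\nu$.
This regime is stated as open in \cite{Ng2}, and it is described in \cite{DT}
as the barrier for perturbative methods around Lamb--Oseen vortices.

In this paper, we describe the solution in that regime. We determine the exact
size of the Lamb--Oseen error for all $t\le1$. We then give a different
approximation, which keeps Gallay's rate $O(\nu)$ before, at, and shortly
after the collision time.

\subsection{Setting and main results}
We write $v^f=K*f$ and decompose $\omega^\nu=\sum_k\omega_k^\nu$, where
\begin{equation}\label{eq:NS}
 \partial_t\omega_k^\nu+v^{\omega^\nu}\cdot\nabla\omega_k^\nu
 =\nu\Delta\omega_k^\nu,\qquad \omega_k^\nu(0)=\Gamma_k\delta_{z_k^0}.
\end{equation}
Let $\Rot_\theta$ be the rotation of angle $\theta$. For $\beta\in\R$, we set
\[
 \mathcal F_k(Z)=\tfrac12Z_k-\beta Z_k^\perp+\sum_{j\ne k}\Gamma_jK(Z_k-Z_j).
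\]
We adopt the normalization of \cite{Ng1}.

\begin{definition}
The data $(\Gamma,z^0,\beta)$, with the $z_k^0$ distinct, form a normalized
collapsing configuration if $\mathcal F(z^0)=0$. The solution of \eqref{eq:PV}
is then $z_k(t)=\sqrt{1-t}\,\Rot_{-\beta\log(1-t)}z_k^0$, and we put
$z_k(1)=0$.
\end{definition}

Our first result contains \eqref{eq:Nguyen} and its endpoint $\gamma=1$, with
a matching lower bound.

\begin{theorem}\label{thm:sharp}
Fix a normalized collapsing configuration of three vortices. There are
$c,C,\nu_0>0$ such that, for $0<\nu\le\nu_0$ and $0<t\le1$,
\begin{equation}\label{eq:sharp}
 \frac{c\,\nu t}{1-t+\nu}\le\|\omega^\nu(t)-\LO(t)\|_{L^1(\R^2)}
 \le\frac{C\nu t}{1-t+\nu},
\end{equation}
and
\begin{equation}\label{eq:centers}
 \max_k\left|\frac1{\Gamma_k}\int_{\R^2}x\,\omega_k^\nu(t,x)\dd x-z_k(t)\right|
 \le\frac{C\nu^2}{(1-t+\nu)^{3/2}}.
\end{equation}
\end{theorem}

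Our main result describes the collision itself. For $\tau<0$, let
$y_k(\tau)=|\tau|^{1/2}\Rot_{-\beta\log|\tau|}z_k^0$.

\begin{theorem}\label{thm:main}
Fix a normalized collapsing configuration of three vortices. There exist
$\lambda\in\R$ and a smooth solution $\Omega(\tau,y)$ of the Euler equation
$\partial_\tau\Omega+v^\Omega\cdot\nabla\Omega=0$ on $\R\times\R^2$, both
independent of $\nu$, such that for every $T\ge0$ and all small $\nu$,
\begin{equation}\label{eq:main}
 \sup_{0<t\le1+T\nu}\left\|\omega^\nu(t)-\frac1{\nu t}\,
 \Omega\!\left(\frac{t-1}{\nu t}+\lambda\nu\log\frac1\nu,\
 \frac{\Rot_{\beta\log(\nu t)}\,\cdot}{\sqrt{\nu t}}\right)\right\|_{L^1(\R^2)}
 \le C_T\,\nu.
\end{equation}
Moreover, $\Omega=\sum_k\Gamma_k\Omega_k$, where the $\Omega_k(\tau)$ are
Schwartz functions transported by $v^\Omega$. They are equimeasurable with $G$,
they satisfy $\Omega_j\Omega_k=0$ for $j\ne k$, and
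\begin{equation}\label{eq:past}
 \|\Omega_k(\tau)-G(\cdot-y_k(\tau))\|_{L^1}\le C/|\tau|,\qquad\tau<0.
\end{equation}
\end{theorem}

In particular, $\nu\,\omega^\nu(1+\nu\tau,\sqrt\nu\,\Rot_{-\beta\log\nu}\,\cdot)$
converges to $\Omega(\tau)$ in $L^1$ for every $\tau\in\R$, without passing to
a subsequence. Viscosity thus selects the size and the shape of the cores, but
the collision is inviscid. The constant $\lambda$ is defined in
Lemma~\ref{lem:resonance}. If the shift is omitted, \eqref{eq:main} holds with
$\nu\log(1/\nu)$ in place of $\nu$.

The proofs extend to $N$ vortices. Let $z$ solve \eqref{eq:PV} on $[0,1)$, and
suppose that, for some $d>0$,
\begin{equation}\label{eq:rate}
 |z_j(t)-z_k(t)|\ge4d\sqrt{1-t},\qquad j\ne k.
\end{equation}
The collision need not be self-similar or involve all the vortices. The
coefficients of the linearization of \eqref{eq:PV} along $z$ are $O(1/(1-t))$.
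Hence there is always an exponent $q_0$ such that its solutions satisfy
\begin{equation}\label{eq:growth}
 |h(t)|\le C\left(\frac{1-t'}{1-t}\right)^{q_0}|h(t')|,\qquad0\le t'\le t<1.
\end{equation}

\begin{theorem}\label{thm:N}
\textup{(a)} Assume \eqref{eq:rate} and \eqref{eq:growth}, and let $q>q_0$,
$q\ge\frac32$. For all small $\nu$,
\begin{equation}\label{eq:N}
 \|\omega^\nu(t)-\LO(t)\|_{L^1}
 \le C\left(\frac{\nu t}{1-t}+\frac{(\nu t)^{3/2}}{(1-t)^q}\right),
 \qquad0<t<1.
\end{equation}
\textup{(b)} Consider a normalized collapsing configuration of $N$ vortices.
Suppose that all eigenvalues of $\nabla\mathcal F(z^0)$ have real part less
than $2-\vartheta$, where $0<\vartheta<1$. Then Theorem~\ref{thm:main} holds
with $\lambda=0$ and with $\nu^\vartheta$ in place of $\nu$ on the right of
\eqref{eq:main}.
\end{theorem}

We do not determine the inviscid limit at a fixed time $t>1$, a question
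discussed in \cite{GS26}. That would require following the flow up to
$\tau\sim1/\nu$, and we do not know the behavior of $\Omega$ as
$\tau\to+\infty$.

\subsection{Idea of the proof}
\paragraph{Expansion to all orders.}
We use the time $s=-\log(1-t)$ and the rotating frame of \cite{Ng1}, where an
energy with no exponential growth in $s$ is constructed. We accept a growth
$e^{C_0s}$ with a large constant $C_0$. Since the small parameter $\nu e^s$
itself grows exponentially, a residual $(\nu e^s)^{m+1}$ with $m>C_0$ produces
an error that is still a high power of $\nu e^s$. It therefore suffices to
build approximations of every order and to keep $C_0$ independent of the order.
This use of high-order approximations is due to Grenier \cite{Gr00}. Our
expansion follows the scheme of \cite{Ga11,GS24,DG}, and its first terms
correspond to those of \cite{Ng1}.

\paragraph{The weight.}
We weight the remainder by the inverse of the approximate profile plus a small,
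almost constant, positive function. This sum nearly solves the
transport--diffusion equation, so transport and diffusion are harmless. In the
core, we use the cancellation of Gallay and Wayne \cite{GW05}. The added
function plays the role of the plateau in the weights of \cite{Ga11,Ng1}. No
dissipation is used, and the estimate also holds for $\nu=0$.

\paragraph{The Euler solution.}
We obtain $\Omega$ by solving from earlier and earlier times, in the manner of
Merle \cite{Me90}. D\'avila, del Pino, Musso and Parmeshwar \cite{DDMP}
constructed Euler solutions near an expanding triangle, which is the
time-reversed problem, with compactly supported cores. To compare with the
viscous flow, we need Gaussian cores and bounds on derivatives. These follow
from a polynomial bound on the stretching by the flow
(Lemma~\ref{lem:flow}).

\paragraph{Matching.}
For three vortices, the viscous and inviscid expansions differ by $O(1-t)$,
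apart from one resonant term, which is a time shift. The same energy estimate,
applied to the difference of the two remainders, gives \eqref{eq:main}.

\paragraph{Notation.}
We put $\av x=(1+|x|^2)^{1/2}$. The angular average is $\Pi_0$, and
$f^{\ne}=f-\Pi_0f$. We have $v^G=\phi(|\xi|)\xi^\perp$ with
$\phi(r)=(1-e^{-r^2/4})/(2\pi r^2)$, and we set
\[
 \Lop f=\Delta f+\tfrac12\xi\cdot\nabla f+f,\qquad
 \Lambda f=v^G\cdot\nabla f+v^f\cdot\nabla G.
\]
We freely use the bounds $\|v^f\|_{L^4}\lesssim\|f\|_{L^{4/3}}$ and
$\|v^f\|_{L^\infty}^2\lesssim\|f\|_{L^1}\|f\|_{L^\infty}$.

\section{Linearized center dynamics}\label{sec:centers}
Up to the end of Section~\ref{sec:energy}, we work under the assumptions of
Theorem~\ref{thm:N}(a). We take $\beta=0$ if $z$ is not a self-similar
collapse. The path $Z_0(s)=e^{s/2}\Rot_{-\beta s}z(t)$, with $t=1-e^{-s}$,
solves $Z_0'=\mathcal F(Z_0)$. By \eqref{eq:rate} and by differentiating this
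equation, each difference $a=Z_{0,k}-Z_{0,j}$ with $j\ne k$ satisfies
\begin{equation}\label{eq:a-symbol}
 |a|\ge4d,\qquad|\partial_s^ia|\le C_i|a|,\quad i\ge1.
\end{equation}
Let $\mathscr A(s)=\nabla\mathcal F(Z_0(s))$. Condition \eqref{eq:growth} says
that the propagator of $h'=\mathscr Ah$ from $s'$ to $s$ has norm at most
$Ce^{(q_0+1/2)(s-s')}$.

For a normalized collapsing configuration, $Z_0=z^0$ and $\mathscr A$ is
constant. If its spectrum lies in $\{\operatorname{Re}<2\}$, we can and do take
$q=\frac32$. This is always the case for three vortices.

\begin{proposition}[{\cite[Section 2]{Ng1}; see also \cite{Ar10}}]\label{prop:spectrum}
For a normalized collapsing configuration with $N=3$, the eigenvalues of
$\mathscr A$ are $0,0,1,1,\frac12\pm i\beta$. The vector
$\mathsf e=z^0-2\beta(z^0)^\perp$ satisfies $\mathscr A\mathsf e=\mathsf e$.
Moreover, $\sum_k\Gamma_k|z_k^0|^2=0$, and the $\Gamma_k$ are not all of one
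sign.
\end{proposition}

\begin{lemma}\label{lem:resonance}
In the same setting, let $\ell(h)=\sum_k\Gamma_kz_k^0\cdot h_k$ and suppose
that $\ell(V)=0$. There is $\lambda\in\R$ such that the solution of
$h'+(2-\mathscr A)h=(1-e^{-s})^2V$, $h(0)=0$, satisfies
\[
 h(s)=(2-\mathscr A)^{-1}V-\tfrac12\lambda se^{-s}\mathsf e+O(e^{-s}),
\]
with the same bound for all derivatives of the remainder.
\end{lemma}
\begin{proof}
Differentiating the identity
$\sum_k\Gamma_kZ_k\cdot\mathcal F_k(Z)=\frac12\sum_k\Gamma_k|Z_k|^2$ at $z^0$,
we get $\ell\circ\mathscr A=\ell$. Thus $\ker\ell$ is invariant. On this
subspace, $1$ is a simple eigenvalue with eigenvector $\mathsf e$, and the
other eigenvalues have real part at most $\frac12$. Let
$\frac14\lambda\mathsf e$ be the spectral component of $V$ along $\mathsf e$.
The corresponding component of $h$ is
$\frac14\lambda(1-2se^{-s}-e^{-2s})\mathsf e$. The other components converge
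at the rate $e^{-s}$.
\end{proof}

The vector $V$ that defines $\lambda$ in Theorem~\ref{thm:main} is given in
\eqref{eq:V}.

\section{Coordinates at the viscous scale}
\subsection{The rescaled system}
We set
\[
 \tau=\frac{t-1}\nu,\qquad y=\frac{\Rot_{\beta\log\nu}\,x}{\sqrt\nu},\qquad
 \omega_k^\nu(t,x)=\frac{\Gamma_k}\nu\rho_k(\tau,y).
\]
This change of variables preserves the $L^1$ norm of the vorticity, and
\eqref{eq:NS} becomes
\begin{equation}\label{eq:inner}
 \partial_\tau\rho_k+u\cdot\nabla\rho_k=\nu\Delta\rho_k,\qquad
 u=v[\rho]:=\sum_j\Gamma_jv^{\rho_j}.
\end{equation}
For $\tau<0$, we use the notation
\[
 t=1+\nu\tau,\qquad\delta=\varepsilon^2=\frac t{|\tau|},\qquad
 D=|\tau|\partial_\tau.
\]
If $\nu>0$, then $\delta=\nu t/(1-t)$ and $D=\mathrm d/\mathrm ds$. We also
allow $\nu=0$. Then $t=1$, and \eqref{eq:inner} is the Euler equation. In both
cases, $D\delta=1/|\tau|$ and $\nu=(1-t)/|\tau|$.

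We need three known facts about \eqref{eq:NS}. First, $\rho_k$ is a smooth
probability density, and
\begin{equation}\label{eq:Nash}
 \|\rho_k\|_{L^\infty}\le C/t
\end{equation}
with a universal constant \cite{CL95}. Second, for fixed $\nu$ and $0<b<1$,
we have \cite{CL95,GG05}
\begin{equation}\label{eq:CL}
 |\omega_k^\nu(t,x)|\le\frac{C_{\nu,b}}t
 \exp\left(-\frac{b|x-z_k^0|^2}{4\nu t}\right).
\end{equation}
By parabolic regularity, the derivatives also decay rapidly for $t>0$. Third,
for small $\nu$ and $0<t\le\frac12$, Gallay's theorem \cite{Ga11} gives
\begin{equation}\label{eq:Gallay}
 \left\|\omega_k^\nu(t)-\frac{\Gamma_k}{\nu t}
 G\!\left(\frac{\cdot-z_k(t)}{\sqrt{\nu t}}\right)\right\|_{L^1}\le C\nu t.
\end{equation}

\subsection{Profiles and their equations}
Consider centers $Z_k(\tau)$ and profiles $w_k=G+\delta W_k$, where
$W_k(\tau,\xi)$ has zero mass and zero first moments. To the pair $(W,Z)$ we
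associate
\begin{equation}\label{eq:ansatz}
 \bar\rho_k=\frac1tw_k(\tau,\xi_k),\qquad
 \xi_k=\frac{\Rot_{\beta\log|\tau|}(y-Y_k)}{\sqrt t},\qquad
 Y_k=|\tau|^{1/2}\Rot_{-\beta\log|\tau|}Z_k,
\end{equation}
and $\bar u=v[\bar\rho]$. The pair $(0,Z_0)$ corresponds to $\LO$. With
$a_{kj}=Z_k-Z_j$, we define $B_k$, $b_k$ and $c_k$ by
\begin{gather*}
 B_k(\xi)=\sum_{j\ne k}\Gamma_j\int K\bigl(a_{kj}+\varepsilon(\xi-\xi')\bigr)
 w_j(\xi')\dd\xi',\\
 \varepsilon b_k=B_k-\int B_kw_k,\qquad
 \varepsilon^4c_k=\int B_kw_k-\sum_{j\ne k}\Gamma_jK(a_{kj}).
\end{gather*}

\begin{lemma}\label{lem:residual}
The residual $r_k=(\partial_\tau+\bar u\cdot\nabla-\nu\Delta)\bar\rho_k$ equals
$t^{-2}\mathcal R_k(\xi_k)$, where
\begin{equation}\label{eq:residual}
 \begin{aligned}
 \mathcal R_k&=\delta\mathcal P_k-\varepsilon\,\mathcal C_k\cdot\nabla w_k,\\
 \mathcal C_k&=DZ_k-\mathcal F_k(Z)-\varepsilon^4c_k,\\
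 \mathcal P_k&=\Gamma_k\Lambda W_k+b_k\cdot\nabla G+|\tau|^{-1}\mathcal M_k,\\
 \mathcal M_k&=\bigl(tD+1-(1-t)\Lop\bigr)W_k
  +t\bigl(\Gamma_kv^{W_k}+b_k-\beta\xi^\perp\bigr)\cdot\nabla W_k.
 \end{aligned}
\end{equation}
The function $\mathcal P_k$ has zero mass and zero first moments. Moreover,
\begin{equation}\label{eq:radial}
 |\tau|\Pi_0\mathcal P_k=\bigl(tD+1-(1-t)\Lop\bigr)\Pi_0W_k
 +t\,\Pi_0\bigl[(\Gamma_kv^{W_k^{\ne}}+b_k)\cdot\nabla W_k^{\ne}\bigr].
\end{equation}
\end{lemma}
\begin{proof}
We have $\xi_j=\xi_k+a_{kj}/\varepsilon$ and
\begin{equation}\label{eq:Ydot}
 \dot Y_k=\sum_{j\ne k}\Gamma_jK(Y_k-Y_j)
 +|\tau|^{-1/2}\Rot_{-\beta\log|\tau|}\bigl(DZ_k-\mathcal F_k(Z)\bigr).
\end{equation}
The chain rule and the homogeneity of $K$ give the first line of
\eqref{eq:residual}, with
\[
 \delta\mathcal P_k=\delta Dw_k-\nu\Lop w_k
 +(\Gamma_kv^{w_k}+\delta b_k-\delta\beta\xi^\perp)\cdot\nabla w_k.
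\]
Inserting $w_k=G+\delta W_k$, we find the stated form of $\mathcal P_k$. The
fields $v^{w_k}$, $b_k$ and $\xi^\perp$ are divergence free and have zero mean
against $w_k$. This gives the moment conditions. Finally, if $f$ is radial and
$b$ is divergence free, then $\Pi_0(b\cdot\nabla f)=0$ and
$\Pi_0(v^f\cdot\nabla W_k)=0$. This gives \eqref{eq:radial}.
\end{proof}

\section{Approximate solutions of arbitrary order}
\subsection{Function classes}
Let $\alpha=\frac14(q-\frac32)\ge0$. For $\nu>0$, our expansion parameter is
$\mu=\sqrt\nu\,e^{(1/2+\alpha)s}$. We treat $(\mu,s)$ as independent variables,
so that
\[
 |\tau|^{-1/2}=\mu e^{-\alpha s},\qquad\varepsilon=\mu e^{-\alpha s}\sqrt t,
 \qquad D=\partial_s+(\tfrac12+\alpha)\mu\partial_\mu.
\]
For three vortices, $\alpha=0$ and $\mu^2=\nu/(1-t)$.

Let $\mathcal G$ be the space of smooth functions $f$ such that each derivative
obeys a bound $|\nabla^if|\le C_i\av\xi^{l_i}G$. A subset of $\mathcal G$ is
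\emph{bounded} if $C_i$ and $l_i$ can be chosen uniformly on it. The subspace
of functions with zero mass and zero first moments is $\mathcal G_0$.

A smooth function $f(\mu,s)$ on $[0,\mu_0]\times(0,\infty)$, with values in
$\mathcal G$ or in a Euclidean space, is \emph{admissible} if every
$\partial_\mu^i(t\partial_s)^jf$ has bounded range. Here $\mu_0>0$ is small and
may be decreased. The functions $t$, $\sqrt t$ and $\varepsilon$ are
admissible. Admissibility is preserved by products, by $\Pi_0$, $\Lop$,
$\Lambda$, $tD$, and by $(f,g)\mapsto v^f\cdot\nabla g$.

The next lemma is known \cite{Ga11,GS24,DG}. We include a proof because we
need uniform bounds.

\begin{lemma}\label{lem:inverse}
The operator $\Lambda$ is invertible on $\{f\in\mathcal G_0:\Pi_0f=0\}$, and its
inverse maps bounded sets to bounded sets.
\end{lemma}
\begin{proof}
Let $\psi^w=\frac1{2\pi}\log|\cdot|*w$ and $\mathsf A=2\phi/G$. Then
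$\Lambda w=\phi\,\partial_\theta(w+\psi^w/\mathsf A)$. For $\Pi_0w=0$, the
equation $\Lambda w=f$ therefore reads
\begin{equation}\label{eq:Fredholm}
 w+\frac{\psi^w}{\mathsf A}=\tilde f,\qquad
 \tilde f(\xi)=\frac1{2\pi\phi}\int_0^{2\pi}\theta f(\Rot_\theta\xi)\dd\theta.
\end{equation}
The map $f\mapsto\tilde f$ preserves bounded subsets of $\mathcal G$. On
$\{w\in L^2(\mathsf A\dd\xi):\Pi_0w=0\}$, the operator
$w\mapsto\psi^w/\mathsf A$ is symmetric and Hilbert--Schmidt. If $w$ solves
\eqref{eq:Fredholm} in this space, then $\psi^w$ is bounded and
$\Delta\psi^w=\tilde f-\psi^w/\mathsf A$. Elliptic regularity bounds all
derivatives of $\psi^w$. Hence $w\in\mathcal G$, with bounds depending only on
those of $\tilde f$ and on $\|w\|_{L^2(\mathsf A)}$.

The kernel of $\Lambda$ in $L^2(G^{-1}\dd\xi)$ is spanned by the radial
functions and by $\partial_1G,\partial_2G$ \cite{Ma11}. So the kernel in
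\eqref{eq:Fredholm} is spanned by $\partial_1G,\partial_2G$. Since
$\mathsf A\,\partial_iG=-\xi_i\phi$ and $f$ has zero first moments, $\tilde f$
is orthogonal to this kernel. The Fredholm alternative gives a solution, and
we remove its first moments by adding an element of the kernel.
\end{proof}

\begin{lemma}\label{lem:interaction}
Suppose that $W_k\in\mathcal G_0$ and $Z-Z_0$ are admissible, and that $Z=Z_0$
at $\mu=0$. Then $c_k$ is admissible, and $b_k\cdot\nabla$ preserves
admissibility. The coefficient of $\mu^n$ in $b_k$ involves only the
coefficients of $Z$ of order at most $n$ and those of $W$ of order less than
$n$. At $\mu=0$,
\begin{equation}\label{eq:leading}
 b_k=\Sigma_k\xi,\qquad
 c_k=\frac12\sum_{j\ne k}\Gamma_j\int\nabla^2K(a_{kj})[\xi,\xi](W_k+W_j)\dd\xi,
\end{equation}
where $\Sigma_k=\sum_{j\ne k}\Gamma_j\nabla K(Z_{0,k}-Z_{0,j})$.
\end{lemma}
\begin{proof}
Let $f$ range over a bounded subset of $\mathcal G$. We claim that
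\[
 \mathcal K(\varepsilon,a,\xi)=\int K\bigl(a+\varepsilon(\xi-\xi')\bigr)f(\xi')\dd\xi'
\]
is smooth for $0\le\varepsilon\le1$ and $|a|\ge2d$, and that each
$|a|^i\nabla_a^i\partial_\varepsilon^j\nabla_\xi^l\mathcal K$ is bounded by a
polynomial in $|\xi|$. We write $K=K^\sharp+K^\flat$, where
$|\nabla^iK^\sharp(x)|\le C_i\av x^{-1-i}$, and $K^\flat\in L^1$ is supported in
$|x|\le d$. For $K^\sharp$, we differentiate under the integral and use
$\av a\lesssim\av{a+\varepsilon(\xi-\xi')}\av{\xi-\xi'}$. The contribution of
$K^\flat$ is
\[
 \varepsilon^{-2}\int K^\flat(x)f\left(\xi+\frac{a-x}\varepsilon\right)\dd x.
\]
Here $|a-x|\ge|a|/2$. For every $L$, this term and each of its derivatives are
therefore bounded by $(\varepsilon/|a|)^L$ times a polynomial in $|\xi|$. The
claim follows.

Set $\mathcal I(f,g)=\iint K(a+\varepsilon(\xi-\xi'))f(\xi)g(\xi')$. The
Biot--Savart law for radial functions gives
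$\mathcal I(G,G)=K(a)(1-e^{-|a|^2/(8\varepsilon^2)})$. If $f$ or $g$ lies in
$\mathcal G_0$, then $\mathcal I(f,g)=O(\varepsilon^2)$. Since
$w_k=G+\varepsilon^2W_k$, the expression defining $\varepsilon^4c_k$ vanishes to
fourth order at $\varepsilon=0$. The one defining $\varepsilon b_k$ vanishes to
first order, and $W$ enters it only with the factor $\varepsilon^2$. By Taylor's
formula, $b_k$ and $c_k$ obey the same bounds as $\mathcal K$, and
\eqref{eq:leading} holds. We conclude by the chain rule and
\eqref{eq:a-symbol}.
\end{proof}

\subsection{The formal solution}
\begin{proposition}\label{prop:formal}
There are formal series $W=\sum_{n\ge0}\mu^nW_n(s)$ and
$Z=Z_0+\sum_{n\ge4}\mu^nZ_n(s)$ that solve $\mathcal C=0$ and $\mathcal P=0$ to
all orders in $\mu$. The functions $W_{n,k}\in\mathcal G_0$ and $t^{-2}Z_n$,
$n\ge4$, are admissible.
\end{proposition}
\begin{proof}
Assume that the coefficients of order less than $n$ are known. We determine
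$Z_n$, $W_n^{\ne}$ and $\Pi_0W_n$, in this order.

For $n\ge1$, the coefficient of $\mu^n$ in $\mathcal C=0$ is
\begin{equation}\label{eq:Zn}
 Z_n'+\bigl(n(\tfrac12+\alpha)-\mathscr A\bigr)Z_n=T_n,
\end{equation}
where $T_n$ is known. It comes from $\varepsilon^4c$ and from the terms of
$\mathcal F(Z)$ that are at least quadratic in $Z-Z_0$. Hence $t^{-2}T_n$ is
admissible, and $T_n=0$ for $n\le3$. We take $Z_n(0)=0$. For $n\ge4$, we have
$n(\frac12+\alpha)\ge q+\frac12>q_0+\frac12$. So the propagator of
\eqref{eq:Zn} decays exponentially, and $|Z_n|\lesssim t^2$. The equation then
bounds all $t\partial_s$ derivatives of $t^{-2}Z_n$.

The coefficient of $\mu^n$ in $\mathcal P_k^{\ne}=0$ prescribes
$\Gamma_k\Lambda W_{n,k}^{\ne}$ in terms of known admissible functions. By
Lemma~\ref{lem:residual}, the right-hand side lies in $\mathcal G_0$. We apply
Lemma~\ref{lem:inverse} to it and to its $t\partial_s$ derivatives.

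Finally, the coefficient of $\mu^n$ on the right of \eqref{eq:radial} vanishes
if $f=\Pi_0W_{n,k}$ solves
\begin{equation}\label{eq:fn}
 t\partial_sf+\bigl(1+n(\tfrac12+\alpha)t\bigr)f-(1-t)\Lop f=tS,
\end{equation}
where $S$ is known, admissible, radial, and of zero mass. We take
\[
 f(s)=\int_0^s\frac{e^{s'}-1}{e^s-1}\,e^{-n(\frac12+\alpha)(s-s')}
 \exp\Bigl(\log\frac{t(s)}{t(s')}\,\Lop\Bigr)S(s')\dd s'.
\]
The first factor is at most $e^{-(s-s')}$. Mehler's formula
\[
 e^{r\Lop}(Gg)(\xi)=G(\xi)\int g\bigl(e^{-r/2}\xi+\sqrt{1-e^{-r}}\,\xi'\bigr)G(\xi')\dd\xi'
\]
shows that $e^{r\Lop}$ preserves bounded subsets of $\mathcal G$, uniformly in
$r\ge0$. Thus $f$ is bounded in $\mathcal G_0$, and it is admissible by
\eqref{eq:fn}.
\end{proof}

\begin{lemma}\label{lem:first}
We have $W_{0,k}=F_k:=-\Gamma_k^{-1}\Lambda^{-1}(\Sigma_k\xi\cdot\nabla G)$. For
a normalized collapsing configuration with $\alpha=0$, the $F_k$ do not depend
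on $s$, and $T_4=t^2V$, where
\begin{equation}\label{eq:V}
 V_k=\frac12\sum_{j\ne k}\Gamma_j\int\nabla^2K(z_k^0-z_j^0)[\xi,\xi](F_k+F_j)\dd\xi.
\end{equation}
Moreover, $\sum_k\Gamma_kz_k^0\cdot V_k=0$.
\end{lemma}
\begin{proof}
The matrix $\Sigma_k$ is symmetric and trace free. In its eigenbasis,
$\xi\cdot\Sigma_k\xi$ is a multiple of $r^2\cos2\theta$. By
\eqref{eq:Fredholm}, $F_k$ is a radial function times $\sin2\theta$. The same
is true of the stream function of $\Gamma_kv^{F_k}+\Sigma_k\xi$. Hence
$(\Gamma_kv^{F_k}+\Sigma_k\xi)\cdot\nabla F_k$ is a radial function times
$\sin4\theta$. So $S=0$ in \eqref{eq:fn} for $n=0$, as in \cite{Ga11,Ng1}, and
$W_{0,k}=F_k$. Formula \eqref{eq:V} follows from \eqref{eq:leading}.

Differentiating $a\cdot K(a)=0$ twice, we get
$a\cdot\nabla^2K(a)[\xi,\xi]=-2\xi\cdot\nabla K(a)\xi$. Since $\nabla^2K$ is odd,
\[
 \sum_k\Gamma_kz_k^0\cdot V_k=-\sum_k\Gamma_k\int(\xi\cdot\Sigma_k\xi)F_k\dd\xi=0,
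\]
by the orthogonality of $\cos2\theta$ and $\sin2\theta$.
\end{proof}

\subsection{Truncation and the residual}
\begin{definition}
Let $m\ge3$ be an integer and $M=8m+7$. An approximation of order $m$ is a pair
$(\bar W,\bar Z)$ such that $\bar W_k\in\mathcal G_0$ and $t^{-2}(\bar Z-Z_0)$
are admissible, and whose Taylor coefficients at $\mu=0$ agree up to order $M$
with those of Proposition~\ref{prop:formal}.
\end{definition}

The truncated series is an example. We use an approximation on the interval
\[
 I_\nu=\bigl\{\tau:\ -1/\nu<\tau\le-\tau_0,\ \ \nu^{3/2}\le(1-t)^q\bigr\}.
\]
The threshold $\tau_0$ is large, depending on the approximation but not on
$\nu$, and we assume $\nu\le1/(2\tau_0)$. When $q=\frac32$, the last condition
in $I_\nu$ is automatic. In general it reads $\mu^3\le e^{-\alpha s}$, so that
$\mu\le|\tau|^{-1/8}$ on $I_\nu$.

The functions $\mathcal P_k$ and $t^{-1}\mathcal C_k$ are admissible, and their
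Taylor coefficients vanish up to order $M$. Therefore, on $I_\nu$,
\begin{equation}\label{eq:Rbound}
 |\nabla^i\mathcal R_k|\le C_i\,t\,|\tau|^{-m-1}\av\xi^{l_i}G.
\end{equation}
Using \eqref{eq:Ydot}, we also have
\begin{equation}\label{eq:appbounds}
 \bar W_k=F_k+O(\mu)\ \text{in }\mathcal G,\qquad
 |\bar Z-Z_0|\lesssim t^2\mu^4,\qquad|a_{kj}|\ge3d,\qquad|\dot Y_k|\le1.
\end{equation}

\paragraph{The inviscid approximation.}
In the setting of Theorem~\ref{thm:main} or Theorem~\ref{thm:N}(b), we also run
the recursion for $\nu=0$. Then $t=1$, $\mu=|\tau|^{-1/2}$ and
$D=\frac12\mu\partial_\mu$, and we look for coefficients independent of $s$.
Equations \eqref{eq:Zn} and \eqref{eq:fn} become $(\frac n2-\mathscr A)Z_n=T_n$
for $n\ge4$ and $(1+\frac n2)f=S$, which are uniquely solvable. We denote by
$(W^\infty,Z^\infty)$ the resulting series truncated at order $M$. Its first
coefficients are $W_0^\infty=F$ and $Z_4^\infty=(2-\mathscr A)^{-1}V$. The bounds
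\eqref{eq:Rbound} and \eqref{eq:appbounds} hold for it on
$I_0=(-\infty,-\tau_0]$. When a distinction is needed, we write
$\bar\rho^\nu,\bar u^\nu,r^\nu$ and $\bar\rho^0,\bar u^0,r^0$.

\section{The weighted energy estimate}\label{sec:energy}
We fix an approximation of order $m$, with $\nu\ge0$. From now on, $C$ and the
constants in $\lesssim$ may depend on the approximation, but not on $\nu$,
$\tau$ or $\tau_0$. The constants $C_*$ and $C_0$ are also \emph{independent of
the approximation and of its order}, provided $\tau_0$ is large enough.

\subsection{The weight}
Let $\bar w_k=G+\delta\bar W_k$ and $\mathsf L=\log(1/\delta)$. We define
\[
 \Phi(\xi)=\delta^8\av{\delta\xi}^{-8},\qquad p_k=\bar w_k+\Phi,\qquad
 P_k=\frac1tp_k(\xi_k),\qquad
 \|g\|_\tau^2=\sum_k\int\frac{g_k^2}{P_k}\dd y.
\]
If $g_k=t^{-1}f_k(\xi_k)$, then $\|g\|_\tau^2=\sum_k\int f_k^2/p_k\dd\xi$.

\begin{lemma}\label{lem:weight}
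On $I_\nu$, we have $\frac12(G+\Phi)\le p_k\le\frac32(G+\Phi)$ and
\begin{gather}
 |\nabla\bar w_k|+|\nabla\Phi|\le C_*\mathsf L\,p_k,\label{eq:w1}\\
 \|\av\xi f_k\|_{L^1}+\|f_k\|_{L^{4/3}}\le C_*\|g\|_\tau,\label{eq:w2}\\
 (\partial_\tau+\bar u\cdot\nabla-\nu\Delta)P_k\ge-\frac{C_*}{\sqrt t\,|\tau|}P_k.
 \label{eq:w3}
\end{gather}
\end{lemma}
\begin{proof}
For every $l\ge0$, we have
\begin{equation}\label{eq:floor}
 \av\xi^lG\le C_l\,\mathsf L^l(G+\Phi).
\end{equation}
This is clear for $|\xi|\le\mathsf L$. For $|\xi|\ge\mathsf L$, we use
$\av\xi^{l+8}G\le C_le^{-8|\xi|}\le C_l\delta^8$. It follows that
$\delta(|\bar W_k|+|\nabla\bar W_k|)\le C\delta\mathsf L^C(G+\Phi)\le\frac12(G+\Phi)$,
because $\delta\le1/\tau_0$. This proves the bounds on $p_k$. Together with
\eqref{eq:floor} for $l=1$, it also proves \eqref{eq:w1}. Since
$\int(\av\xi^2p_k+p_k^2)\le C_*$, H\"older's inequality gives \eqref{eq:w2}.

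For \eqref{eq:w3}, we write $P_k=\bar\rho_k+\Phi_k$, where
\begin{equation}\label{eq:Phik}
 \Phi_k=t^3\left(\frac{\tau^2}t+|y-Y_k|^2\right)^{-4}.
\end{equation}
At fixed $y-Y_k$, this function increases with $\tau$. Moreover,
$|\nabla\Phi_k|\le C_*\sqrt t\,\Phi_k/|\tau|$,
$|\Delta\Phi_k|\le C_*\Phi_k/\tau^2$, and $|\bar u-\dot Y_k|\le C_*/\sqrt t$.
Hence $(\partial_\tau+\bar u\cdot\nabla-\nu\Delta)\Phi_k\ge-C_*\Phi_k/|\tau|$.
The contribution of $\bar\rho_k$ is $r_k$. By \eqref{eq:Rbound} and
\eqref{eq:floor},
\[
 \frac{|r_k|}{P_k}\le C|\tau|^{-m-1}\mathsf L^C
 \le C|\tau|^{-m-1}\delta^{-1/2}\le\frac1{\sqrt t\,|\tau|}.\qedhere
\]
\end{proof}

\subsection{The linear estimate}
\begin{proposition}\label{prop:linear}
Let $[\tau_1,\tau]\subset I_\nu$, and let $u$ be a smooth, bounded,
divergence-free field with
\begin{equation}\label{eq:drift}
 \int_{\tau_1}^\tau\frac{\mathsf L}{\sqrt t}\|u-\bar u\|_{L^\infty}\dd\tau'\le1.
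\end{equation}
Let the $g_k$ have zero mass, be $C^1$ in time and $C^2$ in space, and be
$O(|y|^{-10})$ together with these derivatives. If
\begin{equation}\label{eq:linear}
 (\partial_\tau+u\cdot\nabla-\nu\Delta)g_k+v[g]\cdot\nabla\bar\rho_k=H_k,
\end{equation}
then
\begin{equation}\label{eq:Duhamel}
 |\tau|^{C_0}\|g(\tau)\|_\tau\le C_*\left(|\tau_1|^{C_0}\|g(\tau_1)\|_{\tau_1}
 +\int_{\tau_1}^\tau|\tau'|^{C_0}\|H(\tau')\|_{\tau'}\dd\tau'\right).
\end{equation}
\end{proposition}
\begin{proof}
The operator $\mathcal T=\partial_\tau+u\cdot\nabla-\nu\Delta$ satisfies
\[
 \mathcal T\frac{g^2}P=\frac{2g}P\mathcal Tg-\frac{g^2}{P^2}\mathcal TP
 -2\nu P\Bigl|\nabla\frac gP\Bigr|^2.
\]
Hence $\frac12\frac{\mathrm d}{\mathrm d\tau}\|g\|_\tau^2
\le R_1+R_2+\|g\|_\tau\|H\|_\tau$, where
\[
 R_1=-\frac12\sum_k\int\frac{g_k^2}{P_k^2}\mathcal TP_k\dd y,\qquad
 R_2=-\frac1t\sum_{j,k}\Gamma_j\int f_k\,
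 v^{f_j}\Bigl(\xi+\frac{a_{kj}}\varepsilon\Bigr)\cdot\frac{\nabla\bar w_k}{p_k}\dd\xi.
\]
By \eqref{eq:w1} and \eqref{eq:w3},
\[
 R_1\le C_*\left(\frac1{\sqrt t\,|\tau|}
 +\frac{\mathsf L}{\sqrt t}\|u-\bar u\|_{L^\infty}\right)\|g\|_\tau^2.
\]

We claim that each integral in $R_2$ is at most $C_*\delta\|g\|_\tau^2$ in
absolute value. Let $\mathcal D=\{G\ge\delta^4\}$. This is a disc of radius at
most $4\sqrt{\mathsf L}$. We split $f_k=f_k^{\rm in}+f_k^{\rm out}$ with
$f_k^{\rm in}=f_k\mathbf 1_{\mathcal D}$. Since
$\int_{\mathcal D^c}p_k\le C_*\delta^4$ and
$\int_{\mathcal D^c}p_k^2\le C_*\delta^8$, we have
\begin{equation}\label{eq:out}
 \|f_k^{\rm out}\|_{L^1}+\|f_k^{\rm out}\|_{L^{4/3}}\le C_*\delta^2\|g\|_\tau.
\end{equation}
By \eqref{eq:w1}, \eqref{eq:w2} and the $L^4$ velocity bound, the terms
containing $f_k^{\rm out}$ or $f_j^{\rm out}$ are at most
$C_*\delta^2\mathsf L\|g\|_\tau^2$. It remains to treat the terms with two
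inner factors.

\emph{Self-interaction.} Let $j=k$. Because $K$ is odd and $x\cdot K(x)=0$, we
have $\int f_k^{\rm in}\,v^{f_k^{\rm in}}\cdot\xi=0$. We may therefore replace
$\nabla\bar w_k/p_k$ by
\[
 \mathsf b_k=\frac{\nabla\bar w_k}{p_k}+\frac\xi2
 =\frac{\delta(\nabla\bar W_k+\frac12\xi\bar W_k)+\frac12\xi\Phi}{p_k}.
\]
On $\mathcal D$, we have $\Phi\le\delta^4G$. So \eqref{eq:appbounds} gives
$\|\sqrt{p_k}\,\mathsf b_k\|_{L^4(\mathcal D)}\le(C_*+C\mu)\delta\le2C_*\delta$.
The claim follows from H\"older's inequality with exponents $2,4,4$.

\emph{Other vortices.} Let $j\ne k$ and $\xi,\xi'\in\mathcal D$. Since
$\varepsilon\sqrt{\mathsf L}$ is small and $|a_{kj}|\ge3d$,
\[
 \Bigl|K\Bigl(\xi+\frac{a_{kj}}\varepsilon\Bigr)\Bigr|\le C_*\varepsilon,\qquad
 \Bigl|K\Bigl(\xi+\frac{a_{kj}}\varepsilon-\xi'\Bigr)
 -K\Bigl(\xi+\frac{a_{kj}}\varepsilon\Bigr)\Bigr|\le C_*\delta|\xi'|.
\]
We have $\int f_j^{\rm in}=-\int f_j^{\rm out}$. Hence \eqref{eq:w2} and
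\eqref{eq:out} give
$|v^{f_j^{\rm in}}(\xi+a_{kj}/\varepsilon)|\le C_*\delta\|g\|_\tau$ on
$\mathcal D$. The claim follows because
$\|\nabla\bar w_k/\sqrt{p_k}\|_{L^2}\le C_*$.

Thus $|R_2|\le C_*\|g\|_\tau^2/|\tau|$. Finally,
$\frac1{\sqrt t\,|\tau|}\le\frac1{|\tau|}+\frac\nu{\sqrt t}$, and
$\int\nu t^{-1/2}\dd\tau\le2$. Gronwall's lemma and \eqref{eq:drift} give
\eqref{eq:Duhamel}.
\end{proof}

\subsection{The nonlinear estimate}
\begin{proposition}\label{prop:nonlinear}
Let $m\ge C_0+3$. If $\nu>0$ is small, let $\rho$ be the solution of
\eqref{eq:inner} given by \eqref{eq:NS}, and set $\tau_1=-1/\nu$. If $\nu=0$,
take any $\tau_1<-\tau_0$, and let $\rho$ be the solution with
$\rho(\tau_1)=\bar\rho(\tau_1)$. Then, for $\tau\in I_\nu$ with $\tau>\tau_1$,
the field $u=v[\rho]$ satisfies \eqref{eq:drift}, and
\begin{equation}\label{eq:nonlinear}
 \|\rho(\tau)-\bar\rho(\tau)\|_\tau\le C\,t\,|\tau|^{-m}.
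\end{equation}
The constants $C$ and $\tau_0$ do not depend on $\nu$ or $\tau_1$.
\end{proposition}
\begin{proof}
For $\nu=0$, the classical theory \cite{MB02} gives a global smooth solution
whose velocity has bounded derivatives on compact time intervals. Thus $\rho$
stays in the Schwartz class. In both cases, $g=\rho-\bar\rho$ solves
\eqref{eq:linear} with $H=-r$, and $\|r\|_\tau\lesssim|\tau|^{-m-1}$ by
\eqref{eq:Rbound}. We have $\|g\|_{L^\infty}\lesssim1/t$, by \eqref{eq:Nash} or
by transport. With \eqref{eq:w2}, this gives
\begin{equation}\label{eq:usmall}
 \|u-\bar u\|_{L^\infty}\lesssim t^{-1/2}\|g\|_\tau^{1/2}.
\end{equation}

For fixed $\nu>0$ and $t\to0$, \eqref{eq:CL} and \eqref{eq:Gallay} give
$|f_k|\le C_\nu G^{7/8}$ and $\|f_k\|_{L^1}\le C_\nu t$. Hence
\[
 \int\frac{f_k^2}G\le\|f_k\|_{L^1}^{1/2}\Bigl(\int\frac{|f_k|^3}{G^2}\Bigr)^{1/2}
 \le C_\nu t^{1/2}.
\]
So in both cases $\|g\|_\tau\to0$ as $\tau\downarrow\tau_1$, and the integral in
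\eqref{eq:drift} converges.

As long as \eqref{eq:drift} holds, Proposition~\ref{prop:linear} yields
\[
 \|g\|_\tau\lesssim|\tau|^{-C_0}\int_{\tau_1}^\tau|\tau'|^{C_0-m-1}\dd\tau'
 \le|\tau|^{-m}\,\frac{1-(1-t)^{m-C_0}}{m-C_0}\le t\,|\tau|^{-m}.
\]
We insert this into \eqref{eq:usmall} and use $\mathsf L\le4\delta^{-1/4}$.
Splitting the integral in \eqref{eq:drift} at $t=\frac12$, we bound it by
\[
 C\int_{\tau_1}^\tau t^{-3/4}|\tau'|^{\frac14-\frac m2}\dd\tau'
 \le C\Bigl(\nu^{\frac m2-\frac54}+\tau_0^{\frac54-\frac m2}\Bigr)\le\frac12
\]
for large $\tau_0$. A continuity argument completes the proof.
\end{proof}

\section{The Euler solution}
In this section, $\nu=0$, and we are in the setting of Theorem~\ref{thm:main}
or Theorem~\ref{thm:N}(b).

\subsection{Stretching by the flow}
The velocity gradient has size one in the cores. A direct estimate would
therefore allow exponential stretching. The motion there is close to a steady
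shear, and we use this to obtain a polynomial bound.

\begin{lemma}\label{lem:flow}
Let $u$ be a smooth field with $\|u-\bar u\|_{C^1}\le\tau^{-2}$ on an interval
contained in $I_0$, and let $X(\tau',\tau)$ be its flow. On that interval,
\[
 \|\nabla X(\tau',\tau)\|_{L^\infty}\le C_*\max\{|\tau|,|\tau'|\}^{C_*}.
\]
\end{lemma}
\begin{proof}
All constants in this proof are independent of $m$. We write
\[
 \bar u=\sum_j\Gamma_j\bigl(v^G+\mathsf v_j(\tau)\bigr)(y-Y_j),
\]
where $\mathsf v_j$ is the velocity of the rotated correction $\mu^2W_j^\infty$.
We have $|\nabla^i\mathsf v_j(\tau,\zeta)|\lesssim|\tau|^{-1}\av\zeta^{-1-i}$ for
$i=0,1$, and $|\partial_\tau\mathsf v_j|\lesssim\tau^{-2}$. Hence
$|\nabla u|\lesssim1/|\tau|$ outside the discs $|y-Y_k|\le\frac d2|\tau|^{1/2}$.

Let $U_k(\tau,\zeta)=\bar u(\tau,Y_k+\zeta)-\dot Y_k$ for
$|\zeta|\le d|\tau|^{1/2}$. The last term in \eqref{eq:Ydot} is
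$O(|\tau|^{-5/2})$, and its derivative is $O(|\tau|^{-7/2})$. Apart from this
term, the $\mathsf v_j$, and exponentially small terms, $U_k-\Gamma_kv^G$ equals
\[
 \sum_{j\ne k}\Gamma_j\bigl[K(Y_k-Y_j+\zeta)-K(Y_k-Y_j)\bigr].
\]
Since $|Y_k-Y_j|\ge3d|\tau|^{1/2}$ and $|\dot Y_j|\lesssim|\tau|^{-1/2}$, we
obtain
\begin{equation}\label{eq:U}
 |U_k-\Gamma_kv^G|\lesssim\frac{\av\zeta}{|\tau|},\qquad
 |\nabla(U_k-\Gamma_kv^G)|\lesssim\frac1{|\tau|},\qquad
 |\partial_\tau U_k|\lesssim\frac{\av\zeta}{\tau^2}.
\end{equation}

Let $y(\tau)$ be a trajectory of $u$, let $\dot h=(\nabla u)h$ along it, and put
$\zeta=y-Y_k$. While $|\zeta|\le d|\tau|^{1/2}$, we claim that
\begin{equation}\label{eq:three}
 \Bigl|\frac{\mathrm d\av\zeta}{\mathrm d\tau}\Bigr|\lesssim\frac{\av\zeta}{|\tau|},\qquad
 \Bigl|\frac{\mathrm d(U_k\wedge h)}{\mathrm d\tau}\Bigr|\lesssim\frac{\av\zeta|h|}{\tau^2},\qquad
 \Bigl|\frac{\mathrm d|h|}{\mathrm d\tau}\Bigr|\lesssim\frac{|U_k\wedge h|}{\av\zeta}+\frac{|h|}{|\tau|}.
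\end{equation}
The first bound follows from \eqref{eq:U} and $\zeta\cdot v^G=0$. For the
second, we use
\[
 ((\nabla U_k)U_k)\wedge h+U_k\wedge((\nabla U_k)h)
 =(\operatorname{div}U_k)\,U_k\wedge h=0,
\]
so that only $\partial_\tau U_k$ and $u-\bar u$ contribute. For the third, we
compute
\[
 |h\cdot(\nabla v^G)h|=\frac{|\phi'|}{|\zeta|}|\zeta\cdot h||\zeta^\perp\cdot h|
 \le\frac{|\phi'|}\phi|v^G\wedge h||h|
 \lesssim\frac{|v^G\wedge h||h|}{\av\zeta},
\]
and we use \eqref{eq:U} again.

Let $\chi$ be a smooth cutoff, equal to $1$ on $[0,\frac12]$ and to $0$ on
$[1,\infty)$. We set
\[
 \eta_k=\chi\Bigl(\frac{|\zeta|}{d|\tau|^{1/2}}\Bigr)\frac{|\tau|}{\av\zeta}\,U_k\wedge h,
 \qquad Q=|h|^2+\sum_k\eta_k^2.
\]
On the support of $\chi'$, we have $|\tau||U_k|/\av\zeta\lesssim1$, and the
derivative of the cutoff along the trajectory is $O(1/|\tau|)$. So
\eqref{eq:three} gives $|\dot\eta_k|\lesssim(|\eta_k|+|h|)/|\tau|$. It also gives
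$|\frac{\mathrm d}{\mathrm d\tau}|h||\lesssim Q^{1/2}/|\tau|$ where one of the
cutoffs equals $1$. Elsewhere, this follows from $|\nabla u|\lesssim1/|\tau|$.
Thus $|\dot Q|\lesssim Q/|\tau|$. Since $|h|^2\le Q\lesssim\tau^2|h|^2$, the
lemma follows by integration.
\end{proof}

\subsection{Construction from the infinite past}
\begin{proposition}\label{prop:Euler}
Let $J\ge10$ be an integer. If $m\ge J$ is large enough, there is a solution
$(\Omega_k)$ of \eqref{eq:inner} with $\nu=0$, defined for all $\tau\in\R$, such
that $\tilde\rho_k=\Omega_k-\bar\rho_k^0$ has zero mass and
\begin{equation}\label{eq:tilde}
 \av y^J\sum_{i\le J}|\nabla^i\tilde\rho_k(\tau,y)|\le|\tau|^{-J},\qquad
 \tau\le-\tau_0.
\end{equation}
The functions $\av y^J\nabla^i\Omega_k$, $i\le J$, are bounded on compact time
intervals.
\end{proposition}
\begin{proof}
Let $\rho$ be as in Proposition~\ref{prop:nonlinear}, and let $g=\rho-\bar\rho$.
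Then $\|g\|_{L^1}\lesssim|\tau|^{-m}$. Consider the largest interval
$[\tau_1,\tau_2]\subset I_0$ on which $\max_k\|g_k\|_{C^{J+1}}\le1$. Cutting $K$
smoothly at radius $\varsigma=|\tau|^{-m/(J+3)}$, we get on this interval
\[
 \|v[g]\|_{C^{J+1}}\lesssim\varsigma\|g\|_{C^{J+1}}+\varsigma^{-J-2}\|g\|_{L^1}
 \lesssim|\tau|^{-m/(J+3)}.
\]
For large $m$ and $\tau_0$, Lemma~\ref{lem:flow} applies to $u=v[\rho]$, and $u$
is bounded in $C^{J+1}$.

The higher derivatives of the flow solve the linearized flow equation, with
sources that are polynomials in lower derivatives of the flow and in
derivatives of $u$. By variation of constants and induction,
$|\nabla^iX(\tau',\tau)|\lesssim|\tau'|^A$ for $1\le i\le J+1$ and
$\tau'\le\tau$. The exponent $A$ depends on $J$, but not on $m$.

Integrating along characteristics, we have
\[
 g_k(\tau,y)=-\int_{\tau_1}^\tau\bigl(r_k+v[g]\cdot\nabla\bar\rho_k\bigr)
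 \bigl(\tau',X(\tau',\tau)y\bigr)\dd\tau'.
\]
The function in the first parentheses and its derivatives up to order $J+1$
are bounded at $(\tau',y')$ by $C|\tau'|^{-m/(J+3)}\av{y'-Y_k(\tau')}^{-J}$.
Since $u$ is bounded, $\av y\lesssim|\tau'|\av{X(\tau',\tau)y-Y_k(\tau')}$.
Hence, with $A'$ independent of $m$,
\[
 \av y^J\sum_{i\le J+1}|\nabla^ig_k(\tau,y)|
 \le C\int_{-\infty}^\tau|\tau'|^{A'-m/(J+3)}\dd\tau'\le|\tau|^{-J},
\]
if we take first $m$ and then $\tau_0$ large. Therefore $\tau_2=-\tau_0$.

These bounds are uniform in $\tau_1$, and the equation bounds $\partial_\tau g$.
By the Arzel\`a--Ascoli theorem, a subsequence converges as $\tau_1\to-\infty$ to
a solution on $I_0$ satisfying \eqref{eq:tilde}. The classical theory
\cite{MB02} continues it for all later times, with velocity bounded in $C^J$
on compact time intervals. Transport then propagates the weighted bounds.
\end{proof}

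\section{Matching the viscous and inviscid expansions}
For $N=3$, we set $\vartheta=1$ and take $\lambda$ from
Lemma~\ref{lem:resonance}, applied to the vector \eqref{eq:V}. In the setting of
Theorem~\ref{thm:N}(b), we set $\lambda=0$. Let
\[
 \sigma_\nu=\lambda\nu\log\frac1\nu,\qquad
 (\mathcal S_\nu f)(\tau,y)=\frac1t\,
 f\Bigl(\frac\tau t+\sigma_\nu,\frac{\Rot_{\beta\log t}\,y}{\sqrt t}\Bigr).
\]
In the variables $(\tau,y)$, estimate \eqref{eq:main} compares
$\sum_k\Gamma_k\rho_k$ with $\mathcal S_\nu\Omega$.

\begin{proposition}\label{prop:match}
For every $m$, there is an approximation of order $m$ such that, for
$-\frac1{2\nu}\le\tau\le-\tau_0$ and $i=0,1$,
\begin{align}
 |\nabla^i\bar\rho_k^\nu(\tau,y)-\nabla^i\bar\rho_k^0(\tau+\sigma_\nu,y)|
 &\lesssim\nu^\vartheta|\tau|\,e^{-|y-Y_k|^2/8},\label{eq:m1}\\
 |r_k^\nu(\tau,y)-r_k^0(\tau+\sigma_\nu,y)|
 &\lesssim\nu^\vartheta|\tau|^{-m}e^{-|y-Y_k|^2/8},\label{eq:m2}\\
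 \|\bar\rho_k^\nu(\tau)-\mathcal S_\nu\bar\rho_k^0(\tau)\|_{L^1}
 &\lesssim\nu^\vartheta.\label{eq:m3}
\end{align}
\end{proposition}
\begin{proof}
We write $f\equiv g$ if $e^{\vartheta s}(f-g)$ is admissible on $s\ge\log2$.
Recall that $\mu=|\tau|^{-1/2}$ and $e^{-s}=\nu|\tau|$.

\emph{Step 1: the shifted inviscid approximation.}
For small $\kappa$, put $\mu'=\mu(1-\kappa)^{-1/2}$ and
$\Rot'=\Rot_{\beta\log(1-\kappa)}$. The function $\bar\rho^0(\tau+\kappa|\tau|)$
has the form \eqref{eq:ansatz} with $t=1$ and with the pair
\begin{equation}\label{eq:natural}
 W^\natural(\xi)=\frac{W^\infty(\mu',\Rot'\xi)}{1-\kappa},\qquad
 Z^\natural=\sqrt{1-\kappa}\,(\Rot')^{-1}Z^\infty(\mu').
\end{equation}
In the same variables, $r^0(\tau+\kappa|\tau|)$ becomes
$\mathcal R^\natural(\xi)=\mathcal R^\infty(\mu',\Rot'\xi)$, where
$\mathcal R^\infty=O(\mu^{M+1})$ is the inviscid residual of
$(W^\infty,Z^\infty)$.

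We choose $\kappa=\lambda tse^{-s}\mu^4$. Then $t^{-2}\kappa$ is admissible, and
the shift is $\sigma=\kappa|\tau|=\lambda\nu ts$. The first Taylor coefficients
of \eqref{eq:natural} in $\mu$ are
\[
 W_0^\natural=F,\qquad Z_0^\natural=z^0,\qquad
 Z_1^\natural=Z_2^\natural=Z_3^\natural=0,\qquad
 Z_4^\natural=(2-\mathscr A)^{-1}V-\tfrac12\lambda tse^{-s}\mathsf e.
\]
Let $\mathcal R[W,Z]$ denote the viscous expression \eqref{eq:residual}. We
claim that
\begin{equation}\label{eq:Rnatural}
 \mathcal R[W^\natural,Z^\natural]\equiv\mathcal R^\natural.
\end{equation}
By the proof of Lemma~\ref{lem:interaction}, \eqref{eq:residual} depends
smoothly on the parameter $t\in[\frac12,1]$, which appears in its coefficients
and in $\varepsilon=\mu\sqrt t$. Replacing this parameter by $1$ therefore
changes $\mathcal R$ by a term $\equiv0$. After this replacement, the left side
of \eqref{eq:Rnatural} is the Euler residual of $\bar\rho^0(\tau+\sigma(\tau))$,
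by Lemma~\ref{lem:residual}. That residual is
$r^0+\dot\sigma\,\partial_\tau\bar\rho^0$, evaluated at $\tau+\sigma$. In the
variable $\xi$, the function $\partial_\tau\bar\rho^0$ is admissible, and
$\dot\sigma=\lambda(t+se^{-s})e^{-s}\mu^4\equiv0$. This proves
\eqref{eq:Rnatural}.

\emph{Step 2: comparison of the coefficients.}
We show that $W_n\equiv W_n^\natural$ and $Z_n\equiv Z_n^\natural$ for $n\le M$.
These coefficients do not depend on the order of truncation once it is at
least $n$. In this step, we may thus take that order as large as we wish. By
Lemma~\ref{lem:residual},
\[
 \varepsilon\,\mathcal C_k=\int\xi\,\mathcal R_k\dd\xi,\qquad
 \delta\mathcal P_k=\mathcal R_k+\varepsilon\,\mathcal C_k\cdot\nabla w_k.
\]
So \eqref{eq:Rnatural} shows that the $(W_n^\natural,Z_n^\natural)$ satisfy the
recursion of Proposition~\ref{prop:formal} up to errors $\equiv0$. We subtract
the two recursions and argue by induction, in the same order as before.

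For the centers, we get
$(\partial_s+\frac n2-\mathscr A)(Z_n-Z_n^\natural)\equiv0$. For $n\ge4$, the
homogeneous solutions decay at an exponential rate strictly larger than
$\vartheta$, except when $n=4$ and $\vartheta=1$. That case is covered by
Lemmas~\ref{lem:resonance} and \ref{lem:first}. Hence $Z_n\equiv Z_n^\natural$.
For the nonradial parts, we use Lemma~\ref{lem:inverse}. The difference $f$ of
the radial parts is admissible, so the terms of \eqref{eq:fn} with a factor
$1-t$ are $\equiv0$. Thus $(\partial_s+1+\frac n2)f\equiv0$, which gives
$f\equiv0$ for $n\ge1$. For $n=0$, we have $W_0=W_0^\natural=F$.

\emph{Step 3: the approximation.}
We define
\[
 (\bar W,\bar Z)=(W^\natural,Z^\natural)
 +\sum_{n\le M}\mu^n\bigl(W_n-W_n^\natural,\,Z_n-Z_n^\natural\bigr).
\]
For $\kappa=0$, the pair \eqref{eq:natural} is a polynomial in $\mu$ of degree at
most $M$. Hence $(\bar W,\bar Z)$ differs from the truncated viscous series by
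$t^2$ times an admissible function that is $O(\mu^{M+1})$. It is therefore an
approximation of order $m$.

By Steps 1 and 2, $\mathcal R[\bar W,\bar Z]\equiv\mathcal R^\natural$. Both
sides have vanishing Taylor coefficients up to order $M$. For $s\ge\log2$,
Taylor's formula and Step 2 give
\begin{equation}\label{eq:differences}
 \mathcal R[\bar W,\bar Z]-\mathcal R^\natural=O(e^{-\vartheta s}\mu^{M+1}),\quad
 \bar W-W^\natural=O(e^{-\vartheta s}),\quad
 \bar Z-Z^\natural=O(e^{-\vartheta s}\mu^4),
\end{equation}
the first two in $\mathcal G$. Since
$1-t\le e^{-\vartheta s}\le\nu^\vartheta|\tau|$, we obtain \eqref{eq:m1} and
\eqref{eq:m2} with $\sigma$ in place of $\sigma_\nu$. We may then replace
$\sigma$ by $\sigma_\nu$, because $|\sigma-\sigma_\nu|\lesssim\nu\log|\tau|$.

Finally, $\mathcal S_\nu\bar\rho^0$ has the form \eqref{eq:ansatz} with
$t=1+\nu\tau$. Its pair is \eqref{eq:natural} with $(\mu,\kappa)$ replaced by
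$(\mu\sqrt t,\,t\sigma_\nu/|\tau|)$. This changes $\mu$ by $O(\mu e^{-s})$ and
$\kappa$ by $O(\nu|\tau|^{-1}\log|\tau|)$. Using \eqref{eq:differences} and
$\partial_\mu Z^\infty=O(\mu^3)$, we bound the left side of \eqref{eq:m3} by
\[
 C\delta e^{-\vartheta s}
 +C|\tau|^{1/2}\Bigl(e^{-\vartheta s}\mu^4+\frac{\nu\log|\tau|}{|\tau|}\Bigr)
 \lesssim\nu^\vartheta.\qedhere
\]
\end{proof}

\section{Proofs of the main results}
\begin{proof}[Proof of Theorem~\ref{thm:N}\textup{(a)}]
We take $m\ge C_0+3$. On $I_\nu$, Proposition~\ref{prop:nonlinear} and
\eqref{eq:w2} give $\|\rho_k-\bar\rho_k\|_{L^1}\lesssim t|\tau|^{-m}\le\delta$.
By \eqref{eq:appbounds}, replacing $(\bar W,\bar Z)$ by $(0,Z_0)$ changes
$\bar\rho_k$ in $L^1$ by at most
\[
 C\left(\delta+\frac{t^2\mu^4}\varepsilon\right)
 =C\left(\frac{\nu t}{1-t}+\frac{(\nu t)^{3/2}}{(1-t)^q}\right).
\]
For the remaining times $t<1$ and small $\nu$, we have $t\ge\frac12$, and the
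bracket on the right is bounded below by a positive constant. The left side of
\eqref{eq:N} never exceeds $2\sum_k|\Gamma_k|$, so the estimate holds there as
well.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:N}\textup{(b)}]
We fix $J\ge C_0+10$. We take $m$ and $\Omega_k$ from
Proposition~\ref{prop:Euler}, and the viscous approximation from
Proposition~\ref{prop:match}. We increase $\tau_0$ to leave room for the shift
$\sigma_\nu$. In Steps 1 and 2, the functions
$\Omega_k,\tilde\rho,\bar\rho^0,\bar u^0,r^0$ are evaluated at $\tau+\sigma_\nu$.

\emph{Step 1: the approach.}
Let $\tau_1=-1/(2\nu)$. On $[\tau_1,-\tau_0]$, we consider the difference of the
two remainders,
\[
 g=(\rho-\bar\rho^\nu)-\tilde\rho.
\]
It solves \eqref{eq:linear} around $\bar\rho^\nu$, with $u=v[\rho]$ and
\[
 H_k=r_k^0-r_k^\nu-\bigl(v[g]+\bar u^\nu-\bar u^0\bigr)\cdot\nabla\tilde\rho_k
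 +\nu\Delta\tilde\rho_k-v[\tilde\rho]\cdot\nabla(\bar\rho_k^\nu-\bar\rho_k^0).
\]
Condition \eqref{eq:drift} holds by Proposition~\ref{prop:nonlinear}. Since
$t\ge\frac12$ and $|Y_k|\lesssim|\tau|^{1/2}$, formula \eqref{eq:Phik} gives
\[
 P_k^{-1/2}\lesssim\tau^4\min\{\av y,\av{y-Y_k}\}^4.
\]
We also have $\|v[g]\|_{L^4}\lesssim\|g\|_\tau$ by \eqref{eq:w2}, and
$\|\bar u^\nu-\bar u^0\|_{L^\infty}\lesssim\nu^\vartheta|\tau|$ by
\eqref{eq:m1}. Using \eqref{eq:tilde}, \eqref{eq:m1}, \eqref{eq:m2} and
\eqref{eq:nonlinear}, we deduce
\[
 \|H\|_\tau\lesssim|\tau|^{4-J}\|g\|_\tau+\nu^\vartheta|\tau|^{5-J},\qquad
 \|g(\tau_1)\|_{\tau_1}\lesssim\nu^{J-4}.
\]
The function $|\tau|^{C_0+5-J}$ is integrable at $-\infty$, and
$J-4-C_0\ge1$. So \eqref{eq:Duhamel} and Gronwall's lemma give
\begin{equation}\label{eq:gfinal}
 \|g(\tau)\|_{L^1}\lesssim\|g(\tau)\|_\tau\lesssim\nu^\vartheta,\qquad
 \tau_1\le\tau\le-\tau_0.
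\end{equation}

\emph{Step 2: the collision.}
Let $e_k=\rho_k-\Omega_k$. By \eqref{eq:gfinal} and \eqref{eq:m1}, we have
$\|e_k(-\tau_0)\|_{L^1}\lesssim\nu^\vartheta$. Moreover,
\[
 (\partial_\tau+u\cdot\nabla-\nu\Delta)e_k=-v[e]\cdot\nabla\Omega_k+\nu\Delta\Omega_k.
\]
On $[-\tau_0,T]$, the quantities $\||K|*|\nabla\Omega_k|\|_{L^\infty}$ and
$\|\Delta\Omega_k\|_{L^1}$ are bounded. The right side thus has $L^1$ norm at
most $C_T(\sum_j\|e_j\|_{L^1}+\nu)$. Transport and diffusion contract $L^1$, so
\begin{equation}\label{eq:efinal}
 \|e_k(\tau)\|_{L^1}\le C_T\nu^\vartheta,\qquad-\tau_0\le\tau\le T.
\end{equation}

\emph{Step 3: the uniform estimate.}
We show that $\|\rho_k-\mathcal S_\nu\Omega_k\|_{L^1}\le C_T\nu^\vartheta$ for
$-1/\nu<\tau\le T$. This gives \eqref{eq:main}.

On $[-\tau_0,T]$, it follows from \eqref{eq:efinal}, the regularity of
$\Omega_k$, and $|t-1|\le C_T\nu$.

On $[\tau_1,-\tau_0]$, we write
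\[
 \rho_k-\mathcal S_\nu\Omega_k=g_k+(\bar\rho_k^\nu-\mathcal S_\nu\bar\rho_k^0)
 +\bigl(\tilde\rho_k(\cdot+\sigma_\nu)-\mathcal S_\nu\tilde\rho_k\bigr).
\]
The first two terms are controlled by \eqref{eq:gfinal} and \eqref{eq:m3}. By
\eqref{eq:tilde} and the equation for $\tilde\rho_k$, the $L^1$ norms of
$\tilde\rho_k$, $|y|\nabla\tilde\rho_k$ and $\partial_\tau\tilde\rho_k$ are
$O(|\tau|^{-J})$. The third term is therefore $O((1-t)|\tau|^{1-J})=O(\nu)$.

For $t\le\frac12$, we first note that \eqref{eq:past} follows from
\eqref{eq:appbounds} and \eqref{eq:tilde}. Here $|\tau|/t\ge1/\nu$, so the shift
$\sigma_\nu$ moves $y_k(\tau/t)$ by $O(\sqrt\nu\,|\sigma_\nu|)=O(\nu)$. Hence
$\mathcal S_\nu\Omega_k$ is within $O(\nu)$ of the $k$th Lamb--Oseen vortex. The
same holds for $\rho_k$, by \eqref{eq:Gallay}.

\emph{Step 4: properties of $\Omega$.}
Step 3 shows that $\Omega_k(\tau)$ is the $L^1$ limit of $\rho_k(\tau)$ as
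$\nu\to0$. It is thus nonnegative and independent of $J$. Since $J$ is
arbitrary, $\Omega_k$ is smooth and lies in the Schwartz class. The integrals
$\int\min\{\Omega_j,\Omega_k\}$ and $\int\Psi(\Omega_k)$, for $\Psi$ Lipschitz
with $\Psi(0)=0$, are conserved. Letting $\tau\to-\infty$ in \eqref{eq:past}, we
find that the first vanishes for $j\ne k$, and that the second equals
$\int\Psi(G)$. This proves the remaining assertions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Theorem~\ref{thm:N}(a) with $q=\frac32$ and the trivial bound show that the
error is $O(\min\{\delta,1\})$. This is the upper bound in \eqref{eq:sharp}.

For $\tau\le-\tau_0$, estimates \eqref{eq:appbounds}, \eqref{eq:w2} and
\eqref{eq:nonlinear} give $|\int y\rho_k\dd y-y_k(\tau)|\lesssim|\tau|^{-3/2}$.
On $[-\tau_0,0]$, this difference stays bounded, because $u$ is bounded there
by \eqref{eq:Nash}. Multiplying by $\sqrt\nu$, we obtain \eqref{eq:centers}.

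We turn to the lower bound. For $\tau\le-\tau_0$, \eqref{eq:appbounds} and
\eqref{eq:nonlinear} give
\[
 \|\omega^\nu(t)-\LO(t)\|_{L^1}
 =\delta\,\Bigl\|\sum_k\frac{\Gamma_k}tF_k(\xi_k)\Bigr\|_{L^1}
 +O\bigl(\delta|\tau|^{-1/2}\bigr).
\]
In units of the core size, the three terms are centered at mutual distances at
least $3d|\tau|^{1/2}$. Hence the norm on the right tends to
$\sum_k|\Gamma_k|\|F_k\|_{L^1}$ as $|\tau|\to\infty$, uniformly in $\nu$. This
limit is positive, since
\[
 \Gamma_1\Sigma_1+\Gamma_2\Sigma_2-\Gamma_3\Sigma_3
 =2\Gamma_1\Gamma_2\nabla K(z_1^0-z_2^0)\ne0.
\]
So the lower bound holds for $\tau\le-\tau_*$, with $\tau_*$ independent of
$\nu$.

Now let $-\tau_*\le\tau\le0$. Theorem~\ref{thm:main} gives
$\|\Omega(\tau')\|_{L^1}=\sum_k|\Gamma_k|$ for all $\tau'$, and hence
$\|\omega^\nu(t)\|_{L^1}\ge\sum_k|\Gamma_k|-C\nu$. On the other hand, $\LO(t)$
contains two Gaussians of opposite signs and of width comparable to $\sqrt\nu$,
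at distance $O(\sqrt\nu)$ from each other. Thus
$\|\LO(t)\|_{L^1}\le\sum_k|\Gamma_k|-c$ with $c>0$ independent of $\nu$. For
small $\nu$, the distance between the two is at least $c/2$. This completes the
proof of \eqref{eq:sharp}.
\end{proof}

\end{document}
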